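\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^4}
\DeclareMathOperator{\Ric}{Ric}

\title[Blow-Up Phenomena for $Q$-Curvature in Dimension Four]{Blow-Up Phenomena for Constant $Q$-Curvature in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a closed four-manifold whose Paneitz operator annihilates only the constants. Druet--Robert and Malchiodi proved that the conformal metrics of constant $Q$-curvature form a compact set up to scaling, unless the total $Q$-curvature is a positive integer multiple of $8\pi^2$. We show that compactness fails at every one of the excluded values, on manifolds other than the sphere. For each $m\geq1$ we construct a smooth metric of total $Q$-curvature $8\pi^2m$ whose conformal class contains a sequence of metrics with $Q\equiv3$ concentrating at exactly $m$ points. Its Paneitz operator is nonnegative and annihilates only the constants. The proof glues $m$ standard bubbles on a background that carries infinitely many small disjoint perturbations, whose sizes are treated as unknowns.
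\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The uniformization problem for surfaces has a well-known analogue in dimension four, in which the Gauss curvature is replaced by Branson's $Q$-curvature and the Laplacian by the Paneitz operator. On a closed connected Riemannian four-manifold $(M,g)$ these are
\[
Q_g=-\frac1{12}\big(\Delta_gR_g-R_g^2+3|\Ric_g|^2\big),\qquad
P_gu=\Delta_g^2u-\operatorname{div}_g\Big(\big(\tfrac23R_g\,g-2\Ric_g\big)\nabla u\Big).
\]
With this normalization the unit sphere has $Q=3$. Under a conformal change,
\begin{equation}\label{conf}
P_{e^{2u}g}=e^{-4u}P_g,\qquad P_gu+2Q_g=2Q_{e^{2u}g}\,e^{4u}.
\end{equation}
Hence the quadratic form
\[
E_g(\phi)=\int_M\Big((\Delta_g\phi)^2+\tfrac23R_g|\nabla\phi|^2-2\Ric_g(\nabla\phi,\nabla\phi)\Big)dv_g
\]
of $P_g$ is conformally invariant. So is the total $Q$-curvature, which by the Chern--Gauss--Bonnet formula equals
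\begin{equation}\label{GB}
\kappa(g):=\int_MQ_g\,dv_g=4\pi^2\chi(M)-\frac18\int_M|W_g|^2dv_g ,
\end{equation}
where $W_g$ is the Weyl tensor. We call $g$ \emph{positive} if $E_g(\phi)>0$ for every nonconstant $\phi\in H^2(M)$, that is, if $P_g\geq0$ and $\ker P_g=\R$.

When $\kappa(g)>0$, the conformal metrics of constant $Q$-curvature correspond, up to scaling, to the solutions of
\begin{equation}\label{main}
P_gu+2Q_g=6e^{4u}.
\end{equation}
Chang and Yang \cite{CY} found a metric of constant $Q$-curvature when $g$ is positive and $\kappa(g)<8\pi^2$. Djadli and Malchiodi \cite{DM} did so whenever
\begin{equation}\label{nonres}
\ker P_g=\R\qquad\text{and}\qquad \kappa(g)\notin\{8\pi^2m:\ m=1,2,\dots\}.
\end{equation}
The values $8\pi^2m$ are called \emph{resonant}. They occur naturally: by \eqref{GB}, every closed orientable hyperbolic four-manifold is resonant.

\subsection{Compactness in dimension four and the main result}

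Druet and Robert \cite{DR} and Malchiodi \cite{Ma} proved that the solutions of \eqref{main} form a compact set when \eqref{nonres} holds. The reason is that each concentration point absorbs exactly $8\pi^2$ of the total $Q$-curvature, and nothing is left elsewhere. This argument gives no bound at resonance. In that case Li, Li and Liu \cite{LLL}, Ndiaye \cite{Nd}, and Ahmedou and Ndiaye \cite{AN} obtained existence and compactness criteria under sign or nondegeneracy conditions on the regular part of the Green's function.

This leaves the four-dimensional form of Schoen's compactness question: \emph{if $\ker P_g=\R$, is the round sphere the only conformal class for which the solution set of \eqref{main} is noncompact?} Gursky \cite{Gu} proved that the round sphere is the only resonant class with nonnegative Yamabe invariant, so the answer is affirmative among such classes. Concentrating solutions of fourth-order equations with exponential nonlinearity are known \cite{BDOP,CMM}, but there the equation changes along the sequence. To our knowledge no example in a fixed conformal class, other than the round one, has been given.

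We answer the question in the negative at every resonant value.

\begin{theoremletter}\label{thmA}
Let $(M_0,g_0)$ and $(N,g_N)$ be closed connected four-manifolds with positive metrics, and assume that $\kappa(g_N)>8\pi^2$. Let $m\geq1$ and $\ell\geq8m$ be integers such that
\begin{equation}\label{hyp}
\kappa(g_0)+\ell\big(\kappa(g_N)-8\pi^2\big)>8\pi^2m .
\end{equation}
Then the connected sum $M$ of $M_0$ and $\ell$ copies of $N$ carries a smooth positive metric $g$ with $\kappa(g)=8\pi^2m$ and the following property. There are distinct points $a_1,\dots,a_m\in M$ and smooth solutions $u_k$ of \eqref{main} such that
\[
e^{4u_k}dv_g\rightharpoonup\frac{8\pi^2}{3}\sum_{i=1}^m\delta_{a_i}\qquad\text{as }k\to\infty .
\]
In particular $\max_Mu_k\to\infty$. The metrics $e^{2u_k}g$ represent infinitely many isometry classes.
\end{theoremletter}

Let $\Sigma_\gamma$ be the closed orientable surface of genus $\gamma$. In Lemma \ref{example} we give a positive metric with $\kappa=12\pi^2$ on $\Sigma_2\times\Sigma_4$. Taking for $M_0$ the round sphere, we obtain an unconditional statement.

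\begin{corollaryletter}\label{corB}
For every $m\geq1$, the connected sum of $8m$ copies of $\Sigma_2\times\Sigma_4$ has a smooth metric $g$ with $P_g\geq0$, $\ker P_g=\R$ and $\kappa(g)=8\pi^2m$ for which the solution set of \eqref{main} is not compact, even modulo conformal diffeomorphisms.
\end{corollaryletter}

Thus none of the exceptional values can be removed from the theorem of \cite{DR,Ma}. We do not address whether \eqref{main} is solvable in every resonant class.

\subsection{Background on the problem in other dimensions}

For the Yamabe problem, compactness away from the round sphere was proved for $n\leq24$ by Khuri, Marques and Schoen \cite{KMS}, using the positive mass theorem. Brendle \cite{Br} and Brendle and Marques \cite{BM} disproved it for $n\geq25$. Their metrics contain infinitely many disjoint perturbations, each of which traps one bubble. Marques \cite{Mq} used several of these perturbations at once to obtain solutions with many bubbles; see also Gong and Li \cite{GL}.

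For the $Q$-curvature in dimensions $n\geq25$, the one-bubble construction is due to Wei and Zhao \cite{WZ}, and the construction with many bubbles to Caju and Silva Santos \cite{CS}. Gong, Kim and Wei determined the threshold dimensions, under positivity hypotheses, for operators of order four and six \cite{GKW1} and then of any order $2N$ \cite{GKW2,GKW3}. These results concern $n>2N$. They rest on the fact that in high dimensions a bubble responds more strongly to the nearby Weyl curvature than to the rest of the manifold.

\subsection{Strategy of the proof}

We follow the scheme of \cite{CS}, which goes back to \cite{Br,Mq}. The metric is made flat in a ball, infinitely many disjoint perturbations $\exp(h)$ are built from an algebraic Weyl tensor, and cut-off bubbles are glued in disjoint balls. A Lyapunov--Schmidt reduction then leaves $5m$ equations. To leading order, they ask that the regular part of a certain singular function have zero gradient and zero Laplacian at each of its $m$ poles. Conditions of this kind are familiar from \cite{CL,LLL,AN}.

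In dimension four these equations are nonlocal: every perturbation influences every bubble at leading order. We therefore fix the positions and sizes of the bubbles and solve for the metric. There are three ingredients.

First, a small perturbation with many vanishing moments acts as a negative point source of $Q$-curvature, while a small copy of $N$ acts as a positive one. Sources of both signs are used to solve the equations at one configuration $a=(a_1,\dots,a_m)$.

Second, we move the configuration along a line and cancel the Taylor coefficients of the equations at $a$, one order at a time, as in Borel's lemma. For orders $k\geq3$ negative sources suffice. They have strength $O(r^k)$ at distance about $r$ from $a$, and this keeps the final metric smooth. Between two consecutive orders we reserve a configuration near $a$ for an actual solution.

Third, the resulting infinite system for the strengths is almost triangular, and we solve it by the Schauder fixed point theorem.

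\subsection{Organization of the paper}

Section \ref{s2} introduces the background metrics and the approximate solution, and Section \ref{s3} contains the reduction. The model perturbations are studied in Section \ref{s4}. In Section \ref{s5} we compute the effect of connected sums and of small perturbations. Theorem \ref{thmA} is proved in Section \ref{s6}.

\section{Preliminaries}\label{s2}

A \emph{compact family} is a set of smooth metrics on a fixed closed manifold that is compact in the $C^\infty$ topology. Let $\bar\phi$ denote the mean value of $\phi$. By the G\aa rding inequality and Rellich's theorem, on a compact family of positive metrics we have
\begin{equation}\label{coer}
C^{-1}\|\phi-\bar\phi\|_{H^2}^2\leq E_g(\phi)\leq C\|\phi-\bar\phi\|_{H^2}^2 .
\end{equation}
We say that $g$ is \emph{Euclidean on $\Omega$} if $\Omega$ is an open subset of a fixed coordinate chart and $g=|dy|^2$ there. We fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

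\subsection{The background metrics}

The first lemma is the four-dimensional version of the flattening in \cite[Section 2.1]{CS}.

\begin{lemma}\label{flat}
Let $g$ be positive. There are positive metrics that are Euclidean near a given point and whose total $Q$-curvature is arbitrarily close to $\kappa(g)$.
\end{lemma}

\begin{proof}
In normal coordinates put $g_s=g+\chi(|y|/s)(|dy|^2-g)$. Then $|\partial^j(g_s-g)|\leq Cs^{2-j}$ for $j\leq2$, so $\kappa(g_s)=\kappa(g)+O(s^4)$ by \eqref{GB}. Since $H^2\subset W^{1,4}$,
\[
|E_{g_s}(\phi)-E_g(\phi)|\leq Cs\|\phi-\bar\phi\|_{H^2}^2+C\int_{B_{2s}}|\nabla\phi|^2\leq Cs\|\phi-\bar\phi\|_{H^2}^2 .
\]
By \eqref{coer}, $g_s$ is positive for small $s$.
\end{proof}

Products of hyperbolic surfaces appear as examples with large total $Q$-curvature in \cite{DM}. We choose the ratio of the curvatures so that the product is positive.

\begin{lemma}\label{example}
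The manifold $\Sigma_2\times\Sigma_4$ has a positive metric with $\kappa=12\pi^2$.
\end{lemma}

\begin{proof}
Give $\Sigma_2$ the metric of curvature $-1$ of the Bolza surface. Its first positive Laplace eigenvalue is larger than $3$ (it is $3.83\ldots$, see \cite{Je,SU}). Give $\Sigma_4$ any metric of curvature $-2$. The product has $R=-6$, $|\Ric|^2=10$ and volume $24\pi^2$. Thus $Q=1/2$ and $\kappa=12\pi^2$. Moreover $E(\phi)=\int(\Delta\phi)^2-2|\nabla_{\Sigma_2}\phi|^2$. So the eigenvalues of $P$ are $(\mu_1+\mu_2)^2-2\mu_1$, where $\mu_1$ and $\mu_2$ are Laplace eigenvalues of $\Sigma_2$ and $\Sigma_4$. They are positive unless $\mu_1=\mu_2=0$.
\end{proof}

\subsection{The singular profile}

Fix $m\geq1$ and a smooth probability measure $\omega$ on $M$. For a positive metric $g$, let $G_g$ be the symmetric kernel defined by
\[
P_gG_g(p,\cdot)\,dv_g=\delta_p-\omega,\qquad\int_MG_g(p,\cdot)\,\omega=0 .
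\]
Suppose that $g$ is Euclidean on $\Omega$. Since $\Delta^2\log(1/|y|)=8\pi^2\delta_0$, elliptic regularity gives
\begin{equation}\label{green}
8\pi^2G_g(p,y)=-\log|p-y|+H_g(p,y),\qquad H_g\in C^\infty(\Omega\times\Omega).
\end{equation}
For an $m$-tuple $x=(x_1,\dots,x_m)$ of distinct points of $\Omega$, the \emph{singular profile} is
\[
U^x_g(p)=16\pi^2\sum_{i}G_g(p,x_i)-2\int_MG_g(p,\cdot)\,Q_g\,dv_g .
\]
It is the unique solution of
\begin{equation}\label{profile}
(P_gU+2Q_g)\,dv_g=16\pi^2\sum_i\delta_{x_i}+2\big(\kappa(g)-8\pi^2m\big)\omega,\qquad\int_MU\omega=0 .
\end{equation}
The term with $\omega$ allows us to work with metrics that are not yet resonant. The function
\[
\beta_i(p;x)=U_g^x(p)+2\log|p-x_i|
\]
is smooth in $(p,x)$ for $p$ near $x_i$. We set
\begin{equation}\label{Psi}
\Psi(g,x)=(\Psi_i',\Psi_i'')_{i=1}^m=\big(\nabla_p\beta_i(x_i;x),\ \Delta_p\beta_i(x_i;x)\big)_{i=1}^m\in(\R^4\times\R)^m=\R^{5m}.
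\end{equation}
Among positive metrics that are Euclidean on $\Omega$, the functions $H_g$ and $\beta_i$ depend continuously on $g$, locally uniformly with all derivatives.

\subsection{Approximate solution: the \texorpdfstring{$m$}{m}-bubbles}\label{approx}

Here and in Section \ref{s3}, $x$ is fixed and $\mathcal K$ is a compact family of positive metrics that are Euclidean on the disjoint balls $B_{4\rho}(x_i)$. All estimates are uniform for $g\in\mathcal K$, and $o(1)$ refers to $\lambda\to0$. For small $\lambda>0$ put
\[
\lambda_i=\lambda e^{\beta_i(x_i;x)},\qquad v_i(y)=\log\frac{2\lambda_i}{\lambda_i^2+|y-x_i|^2},\qquad\chi_i(y)=\chi\Big(\frac{|y-x_i|}{\rho}\Big).
\]
Then $(\R^4,e^{2v_i}|dy|^2)$ is the unit sphere minus a pole, $\Delta^2v_i=6e^{4v_i}$, and $\int e^{4v_i}dy=8\pi^2/3$. Define
\[
u_0=U_g^x+\log(2\lambda)+\sum_i\chi_i\log\frac{|y-x_i|^2}{\lambda_i^2+|y-x_i|^2},\qquad w_i=\chi_ie^{4v_i},\qquad w=\sum_iw_i .
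\]
For $\sigma=(\sigma_i',\sigma_i'')_i\in\R^{5m}$ let
\[
S_\sigma=\sum_i\chi_i\Big(\sigma_i'\cdot(y-x_i)+\frac18\sigma_i''|y-x_i|^2\Big).
\]
Finally let $K=\exp(4u_0-4S_{\Psi(g,x)})$, and let $d$ be the distance to $\{x_1,\dots,x_m\}$.

\begin{proposition}\label{error}
The function $u_0$ is smooth, and
\[
(P_gu_0+2Q_g)\,dv_g=(6w+f)\,dv_g+2\big(\kappa(g)-8\pi^2m\big)\omega,
\]
where $f=0$ on each $B_\rho(x_i)$, $|f|\leq C\lambda^2$ and $|\int f\,dv_g|\leq C\lambda^4$. Moreover $|K-w|\leq Cd^2(w+\lambda^4)$ on $M$, and
\[
K-w=e^{4v_i}\big(q_i(y-x_i)+O(d^3)\big)\quad\text{on }B_\rho(x_i),
\]
where $q_i$ is a harmonic quadratic form.
\end{proposition}

\begin{proof}
The logarithm multiplying $\chi_i$ in $u_0$ has bi-Laplacian $6e^{4v_i}-16\pi^2\delta_{x_i}$. It is $O(\lambda^2)$, with all derivatives, where $\nabla\chi_i\neq0$. This gives the equation and the pointwise statements on $f$. Integrating the equation, we find $\int f=16\pi^2m-6\int w=O(\lambda^4)$.

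On $B_\rho(x_i)$ we have $u_0=v_i+\beta_i-\beta_i(x_i;x)$. The function $S_{\Psi(g,x)}$ removes the linear part of $\beta_i$ and the trace of its quadratic part. Outside these balls $K$ and $w$ are $O(\lambda^4)$. The statements on $K-w$ follow.
\end{proof}

\section{Lyapunov--Schmidt reduction}\label{s3}

We look for $u=u_0+\phi$ and $\sigma\in\R^{5m}$ such that
\begin{equation}\label{mod}
(P_gu+2Q_g)\,dv_g=6\exp\big(4u-4S_{\Psi(g,x)+\sigma}\big)dv_g+2\big(\kappa(g)-8\pi^2m\big)\omega .
\end{equation}
This is \eqref{main} when $\Psi(g,x)+\sigma=0$ and $\kappa(g)=8\pi^2m$. We use the measure $d\nu=(w+\lambda^4)dv_g$ and the norms
\[
\|\phi\|_\lambda^2=E_g(\phi)+\int_M\phi^2d\nu,\qquad|\sigma|_\lambda=\sum_i\big(\lambda|\sigma_i'|+\lambda^2|\sigma_i''|\big).
\]
The norm dual to $\|\cdot\|_\lambda$ is denoted by $\|\cdot\|_*$. Direct integration gives
\begin{equation}\label{moments}
\|d\|_{L^{3/2}(\nu)}\leq C\lambda,\qquad\|d^2\|_{L^{3/2}(\nu)}\leq C\lambda^2,\qquad\|d\|_{L^{12}(\nu)}\leq C\lambda^{1/3}.
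\end{equation}
In particular $\|S_\sigma\|_{L^{3/2}(\nu)}\leq C|\sigma|_\lambda$.

Let $\hat\chi_i$ be a cut-off function equal to $1$ on $B_{2\rho}(x_i)$ and supported in $B_{3\rho}(x_i)$. For $\phi\in H^2(M)$, extend $\bar\phi+\hat\chi_i(\phi-\bar\phi)$ to $\R^4$ by the constant $\bar\phi$. We regard the result as a function $\phi_i$ on $\Sp$, by means of the metric $e^{2v_i}|dy|^2$.

\begin{lemma}\label{adams}
We have $\|\phi_i\|_{H^2(\Sp)}\leq C\|\phi\|_\lambda$. For every $q\geq1$ we have $\|\phi\|_{L^q(\nu)}\leq C_q\|\phi\|_\lambda$, and $\int e^{q|\phi|}d\nu\leq C_q$ if $\|\phi\|_\lambda\leq1$.
\end{lemma}

\begin{proof}
Let $\|\phi\|_\lambda\leq1$. By conformal invariance and \eqref{coer}, $E_{\Sp}(\phi_i)=\int(\Delta\phi_i)^2dy\leq C$. The $L^2$ norm of $\phi_i$ on the hemisphere $B_{\lambda_i}(x_i)$ is at most $1$. This proves the first claim.

On a closed four-manifold, $\int e^{q|\cdot|}$ is bounded on bounded subsets of $H^2$, by the inequality of Adams \cite{Ad,Fo}. Applied to $\phi_i$, this gives $\int w_ie^{q|\phi|}\leq C_q$. It also gives $\lambda^4e^{q|\bar\phi|}\leq C_q$, because $\phi_i=\bar\phi$ on a cap of volume at least $c\lambda^4$. Applying it on $M$ to $\phi-\bar\phi$, we then get $\lambda^4\int e^{q|\phi|}dv_g\leq C_q$. The $L^q$ bounds follow by homogeneity.
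\end{proof}

The kernel of $P_{\Sp}-24=\Delta^2-2\Delta-24$ is spanned by the coordinate functions of the sphere. With $z=(y-x_i)/\lambda_i$, these are
\[
Y_{i0}=\frac{1-|z|^2}{1+|z|^2},\qquad Y_{il}=\frac{2z_l}{1+|z|^2},\quad l=1,\dots,4 .
\]
Let $\zeta_i=\chi(3-4\log|y-x_i|/\log\lambda)$. This function equals $1$ on $B_{\lambda^{1/2}}(x_i)$, vanishes outside $B_{\lambda^{1/4}}(x_i)$, and satisfies $\int(\Delta\zeta_i)^2dy\leq C/|\log\lambda|$. Hence the functions $\hat Y_{il}=\zeta_iY_{il}$ satisfy
\begin{equation}\label{cap}
\|\hat Y_{il}-Y_{il}\|_{H^2(\Sp)}=o(1),\qquad\|\hat Y_{il}\|_\lambda\leq C .
\end{equation}

\begin{lemma}\label{linear}
For small $\lambda$ and every $F\in H^{-2}(M)$, there is a unique pair $(\phi,\sigma)\in H^2(M)\times\R^{5m}$ such that
\begin{equation}\label{lin}
P_g\phi-24w(\phi-S_\sigma)=F,\qquad\int_Mw_iY_{il}\phi\,dv_g=0\quad\text{for all }i,l .
\end{equation}
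It satisfies $\|\phi\|_\lambda+|\sigma|_\lambda\leq C\|F\|_*$ and
\begin{equation}\label{mult}
|\sigma|_\lambda\leq C\max_{i,l}|\langle F,\hat Y_{il}\rangle|+o(1)\|\phi\|_\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Write $L=P_g-24w$. By \eqref{cap} and Lemma \ref{adams},
\[
\langle L\phi,\hat Y_{il}\rangle=\big\langle(P_{\Sp}-24)(\hat Y_{il}-Y_{il}),\phi_i\big\rangle=o(1)\|\phi\|_\lambda .
\]
By symmetry and dominated convergence,
\[
\int wS_\sigma\hat Y_{il}=(b_1+o(1))\lambda_i(\sigma_i')_l\quad(l\geq1),\qquad\int wS_\sigma\hat Y_{i0}=(b_0+o(1))\lambda_i^2\sigma_i'' .
\]
Here $b_1>0$ and
\[
b_0=2\int_{\R^4}\frac{|z|^2(1-|z|^2)}{(1+|z|^2)^5}\,dz=2\pi^2\Big(\frac1{12}-\frac14\Big)\neq0 .
\]
Testing \eqref{lin} against $\hat Y_{il}$ therefore gives \eqref{mult}.

We claim that $\|\phi\|_\lambda\leq C\|L\phi\|_*$ under the orthogonality conditions in \eqref{lin}. Otherwise there is a sequence with $\lambda\to0$, $\|\phi\|_\lambda=1$ and $\|L\phi\|_*\to0$. Along a subsequence, each $\phi_i$ converges weakly in $H^2(\Sp)$. The limit is annihilated by $P_{\Sp}-24$ away from the pole, hence everywhere, since a point has zero $H^2$-capacity. It is also orthogonal to the kernel, so it vanishes. By Rellich's theorem $\int w\phi^2\to0$, and then $E_g(\phi)=\langle L\phi,\phi\rangle+24\int w\phi^2\to0$. Finally $\lambda^4\int\phi^2dv_g\leq C\lambda^2\|\phi\|^2_{L^4(\nu)}\to0$. This contradicts $\|\phi\|_\lambda=1$.

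Since $\|wS_\sigma\|_*\leq C|\sigma|_\lambda$, the claim and \eqref{mult} give the a priori estimate. The left-hand sides of \eqref{lin} define a Fredholm operator of index zero from $H^2\times\R^{5m}$ to $H^{-2}\times\R^{5m}$. It is injective, hence bijective.
\end{proof}

\begin{theorem}\label{reduction}
For small $\lambda$ there is a continuous map $\sigma_\lambda:\mathcal K\to\R^{5m}$, with $\sup_{\mathcal K}|\sigma_\lambda|=o(1)$, that has the following property. If $g\in\mathcal K$ satisfies
\[
\kappa(g)=8\pi^2m\qquad\text{and}\qquad\Psi(g,x)+\sigma_\lambda(g)=0,
\]
then \eqref{main} has a smooth solution $u$ such that $e^{4u}dv_g$ has mass $8\pi^2/3+o(1)$ in each ball $B_{\sqrt\lambda}(x_i)$, and mass $o(1)$ outside these balls.
\end{theorem}

\begin{proof}
By Proposition \ref{error}, equation \eqref{mod} reads
\[
P_g\phi-24w(\phi-S_\sigma)=\mathcal E+\mathcal N(\phi,\sigma),
\]
where
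\[
\mathcal E=6(K-w)-f,\qquad\mathcal N(\phi,\sigma)=6K\big(e^{4(\phi-S_\sigma)}-1\big)-24w(\phi-S_\sigma).
\]
For a test function $\varphi$ we have $\lambda^2|\bar\varphi|\leq C\|\varphi\|_\lambda$, so
\[
\Big|\int f\varphi\Big|\leq C\lambda^2\|\varphi-\bar\varphi\|_{L^2}+C\lambda^4|\bar\varphi|\leq C\lambda^2\|\varphi\|_\lambda .
\]
Together with \eqref{moments} and Lemma \ref{adams}, this gives $\|\mathcal E\|_*\leq C\lambda^2$. The form $q_i$ is orthogonal to $\hat Y_{il}$ on every sphere centered at $x_i$. Therefore
\begin{equation}\label{proj}
\langle\mathcal E,\hat Y_{il}\rangle=O(\lambda^3).
\end{equation}

Let $\mathcal B$ be the set of pairs that satisfy the orthogonality conditions and $\|\phi\|_\lambda+|\sigma|_\lambda\leq C_1\lambda^2$. On $\mathcal B$ we have $|S_\sigma|\leq Cd$, and so
\begin{equation}\label{A}
\big|Ke^{4(\phi-S_\sigma)}-w\big|\leq C(w+\lambda^4)A,\qquad A=(d+|\phi|)e^{4|\phi|},\qquad\|A\|_{L^6(\nu)}\leq C\lambda^{1/3},
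\end{equation}
with constants depending on $C_1$. The derivative of $\mathcal N$ in the direction $(\dot\phi,\dot\sigma)$ is
\[
24\big(Ke^{4(\phi-S_\sigma)}-w\big)(\dot\phi-S_{\dot\sigma}).
\]
By H\"older's inequality with exponents $6$, $3/2$ and $6$, the map $\mathcal N$ has Lipschitz constant $O(\lambda^{1/3})$ on $\mathcal B$. Also $\mathcal N(0,0)=0$. Choose $C_1$ large and then $\lambda$ small. Lemma \ref{linear} and the contraction principle give a unique solution $(\phi,\sigma)\in\mathcal B$, and we set $\sigma_\lambda(g)=\sigma$. From \eqref{mult} and \eqref{proj} we get $|\sigma|_\lambda=o(\lambda^2)$, so $|\sigma|=o(1)$.

Now fix $\lambda$ and let $g_j\to g$ in $\mathcal K$. The corresponding pairs are bounded in $H^2\times\R^{5m}$. Every weak limit solves the problem for $g$ and lies in $\mathcal B$. By uniqueness, $\sigma_\lambda$ is continuous.

Under the two conditions in the statement, $u=u_0+\phi$ is a weak solution of \eqref{main}. It is smooth because $e^{4u}\in L^q$ for all $q<\infty$. In this case $e^{4u}=Ke^{4(\phi-S_\sigma)}$, so $\|e^{4u}-w\|_{L^1}=o(1)$ by \eqref{A}.
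\end{proof}

\section{Some preliminary constructions in \texorpdfstring{$\R^4$}{R4}}\label{s4}

We first build perturbations of the Euclidean metric with prescribed total $Q$-curvature. We call the parameter $\eta$ below the \emph{strength} of the perturbation.

\begin{lemma}\label{model}
Let $k\geq1$. There are a smooth trace-free symmetric two-tensor $h$ with compact support in $B_1$, a number $\eta_*>0$, and a continuous function $\mu$ on $[0,\eta_*]$ with $0\leq\mu(\eta)\leq C\sqrt\eta$, such that:
\begin{enumerate}
\item[(a)] $\int y^\gamma h\,dy=0$ for $|\gamma|<k$;
\item[(b)] the metric $\exp(\mu(\eta)h)$ satisfies $|Q|\leq C\eta$ and $\int Q\,dy=-4\pi^2\eta$;
\item[(c)] its conformal class extends to a positive class on $\Sp$ with $\kappa=8\pi^2-4\pi^2\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W\neq0$ be an algebraic Weyl tensor and let $0\neq\varphi\in C_c^\infty(B_1)$. Put
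\[
h_{ij}=\sum_{p,q}W_{ipjq}\,\partial_p\partial_q\Delta^k\varphi .
\]
This tensor is symmetric, trace-free and divergence-free, and it satisfies (a). Taking the Fourier transform shows that $h\neq0$. The metric $\exp(\mu h)$ has volume element $dy$, scalar curvature $O(\mu^2)$ in $C^2$, and Ricci tensor $-\frac\mu2\Delta h+O(\mu^2)$. Hence $Q=O(\mu^2)$ and
\[
\int Q\,dy=\frac1{12}\int\big(R^2-3|\Ric|^2\big)dy=-\frac{\mu^2}{16}\int|\Delta h|^2dy+O(\mu^3).
\]
This smooth function of $\mu$ is strictly decreasing for small $\mu\geq0$. Inverting it gives (b). The metric $4(1+|y|^2)^{-2}\exp(\mu h)$ extends to $\Sp$ and is close to the round one, so it is positive for small $\eta_*$. Its total $Q$-curvature follows from (b) and \eqref{conf}.
\end{proof}

These perturbations produce sources of one sign only. The next lemma shows that this is enough to prescribe the higher derivatives we need. Let $e_1,\dots,e_4$ be the standard basis. For a function $f$ that is smooth near $\overline{B_1}$, put
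\[
Tf(s)=\big(s\nabla f(se_1),\ s^2\Delta f(se_1)\big)\in\R^5 .
\]
Let $T_kf$ be the coefficient of $s^k$ in the Taylor series of $Tf$ at $0$, and define
\[
T_k'f=Tf(1)-\sum_{j<k}T_jf,\qquad T_*f=\big(\nabla f(0),T_2f\big)\in\R^9 .
\]
Let $\mathbb A=\{2<|z|<3\}$ and $f_z(p)=-\log|p-z|$.

\begin{lemma}\label{cone}
{\rm(a)} Let $k\geq3$, let $\Lambda$ be $T_k$ or $T_k'$, and let $R>0$. There are finitely many distinct points $z_j\in\mathbb A$ and continuous functions $t_j:[-1,1]^5\to[0,\infty)$ such that
\[
\sum_jt_j(\theta)\,\Lambda f_{z_j}=R\,\theta .
\]
{\rm(b)} Let $\alpha>0$. There are $b>0$, finitely many distinct points $z_j\in\mathbb A$ and continuous functions $t_j:[-1,1]^9\to[0,\infty)$ such that
\[
\sum_jt_j(\theta)\,T_*f_{z_j}=b\,\theta-2\alpha\,T_*(|p|^2).
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be any of the three functionals and put $V(z)=\Lambda f_z$. We first show that $\xi\cdot V\equiv0$ on $\mathbb A$ implies $\xi=0$. By analyticity, $\xi\cdot V$ vanishes on $\R^4\setminus\{0,e_1\}$.

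A nonzero homogeneous operator of order one or two with constant coefficients does not annihilate $\log|z|$. For order one this is clear. For order two, with symmetric coefficient matrix $a$, it would give $2a=(\operatorname{tr}a)I$, and so $a=0$. The case $\Lambda=T_*$ follows by homogeneity, since the operators $\partial_1\partial_l$ and $\Delta$ are linearly independent. The case $\Lambda=T_k'$ follows by looking at the singularity at $z=e_1$. If $\Lambda=T_k$, then $\xi\cdot V=\partial_1^{k-2}D\log|z|$, where $D$ is homogeneous of order two and is nonzero unless $\xi=0$. Integrating from infinity along lines parallel to $e_1$, we get $D\log|z|=0$, and again $\xi=0$.

It follows that $v_0=\int_{\mathbb A}V\,dz$ is an interior point of the convex cone generated by $V(\mathbb A)$. Otherwise some $\xi\neq0$ would satisfy $\xi\cdot V\geq0$ and $\xi\cdot v_0\leq0$, which forces $\xi\cdot V\equiv0$.

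The function $\int_{\mathbb A}f_z(p)\,dz$ is radial and biharmonic in $B_2$, and its Laplacian is negative. So it equals $c-c'|p|^2$ with $c'>0$, and $v_0=-c'\Lambda(|p|^2)$. In case (a), $v_0=0$, because $T(|p|^2)(s)=s^2(2e_1,8)$. The cone is then all of $\R^5$. In case (b), $-2\alpha T_*(|p|^2)$ is an interior point of the cone.

In both cases, with $b$ small, the required right-hand sides lie in a simplex contained in the cone. Write each vertex as a finite nonnegative combination of values of $V$, and use barycentric coordinates.
\end{proof}

\section{Estimates for the singular profile}\label{s5}

\subsection{Connected sums}

Let $(M_0,g_0)$ be positive and Euclidean on $\Omega$, and let $\omega$ be supported outside $\overline\Omega$. Take finitely many distinct points $y_j\in\Omega$ and closed manifolds $N_j$ with positive metrics $g_j$. Each $g_j$ may range over a compact family, and is Euclidean on a fixed ball with coordinate $z$. Put
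\[
\alpha_j=\frac{\kappa(g_j)}{4\pi^2}-2 .
\]
Fix $\rho$ so small that the balls $\overline{B_{2\rho}(y_j)}$ are disjoint subsets of $\Omega$ and $g_j$ is Euclidean near $\{|z|\leq2\rho\}$. Form the connected sum of $M_0$ with the $N_j$ by the identifications
\[
z=\varepsilon^2\frac{y-y_j}{|y-y_j|^2},\qquad\frac{\varepsilon^2}{2\rho}<|y-y_j|<2\rho .
\]
These maps are conformal, so the conformal classes fit together. We choose a representative $g_\varepsilon$ that equals $g_0$ or $g_j$ outside the balls of radius $2\rho$, and equals the cylindrical metric $|y-y_j|^{-2}|dy|^2$ on the necks $\varepsilon^2/\rho\leq|y-y_j|\leq\rho$. On the remaining annuli we use conformal factors independent of $\varepsilon$. Let $\Omega'=\Omega\setminus\bigcup_j\overline{B_{2\rho}(y_j)}$.

\begin{proposition}\label{sum}
We have $\kappa(g_\varepsilon)=\kappa(g_0)+4\pi^2\sum_j\alpha_j$, and $g_\varepsilon$ is positive for small $\varepsilon$. As $\varepsilon\to0$,
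\[
U^x_{g_\varepsilon}(p)-U^x_{g_0}(p)+8\pi^2\sum_j\alpha_jG_{g_0}(p,y_j)\longrightarrow0
\]
with all derivatives in $(p,x)$, locally uniformly for $p,x_i\in\Omega'$. These statements are uniform in the metrics $g_j$.
\end{proposition}

\begin{proof}
The first claim follows from \eqref{GB}. Let $D(\phi)=\int(|\nabla^2\phi|^2+|\nabla\phi|^2)\,dv_{g_\varepsilon}$. We prove that
\begin{equation}\label{neck}
E_{g_\varepsilon}(\phi)\geq c\,D(\phi),
\end{equation}
with $c>0$ independent of $\varepsilon$. In each neck choose a segment of unit length that contributes at most $CD(\phi)/|\log\varepsilon|$ to $D(\phi)$. For each summand $X$ define $\phi_X\in H^2(X)$ as follows. It equals $\phi$ up to the chosen segments. Across each segment it is joined by a cut-off to the mean of $\phi$ on that segment, and beyond it is constant.

By the Poincar\'e inequality on the segments and conformal invariance,
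\[
\Big|E_{g_\varepsilon}(\phi)-\sum_XE_X(\phi_X)\Big|\leq\frac{CD(\phi)}{|\log\varepsilon|}.
\]
On a neck, the integrand of $D$ is bounded by the Euclidean expression $C(|\nabla^2\phi|^2+|y-y_j|^{-2}|\nabla\phi|^2)\,dy$, and similarly in the coordinate $z$. Hardy's inequality and \eqref{coer} on each $X$ therefore give $\sum_XE_X(\phi_X)\geq c(1-C/|\log\varepsilon|)D(\phi)$. This proves \eqref{neck}.

Put $U_0=U^x_{g_0}-8\pi^2\sum_j\alpha_jG_{g_0}(\cdot,y_j)$. Near $y_j$, it is $\alpha_j\log|y-y_j|$ plus a smooth function. On $N_j$ solve $(P_{g_j}V_j+2Q_{g_j})\,dv_{g_j}=2\kappa(g_j)\delta_{z=0}$. Near $z=0$, the function $V_j$ is $-(\alpha_j+2)\log|z|$ plus a smooth function. We have $|z|=\varepsilon^2/|y-y_j|$ and $|dz|=\varepsilon^2|y-y_j|^{-2}|dy|$. So, after adding a constant to $V_j$, both $e^{2U_0}g_0$ and $e^{2V_j}g_j$ have the form
\[
\exp\big(2\alpha_j\log|y-y_j|+c_j+O(\varepsilon)\big)|dy|^2\qquad\text{on }A_j=\{\varepsilon\leq|y-y_j|\leq2\varepsilon\},
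\]
with the same constant $c_j$. The bound $O(\varepsilon)$ holds with all derivatives in the cylindrical metric.

Join the two conformal factors by a cut-off on $A_j$, and write the resulting metric as $e^{2\widetilde U}g_\varepsilon$. By \eqref{conf}, $\widetilde U$ solves \eqref{profile} for $g_\varepsilon$ up to an error $f\,dv_{g_\varepsilon}$, where $f=O(\varepsilon)$ is supported in $\bigcup_jA_j$. The smooth function $\xi=U^x_{g_\varepsilon}-\widetilde U$ satisfies $P_{g_\varepsilon}\xi=-f$ and $\int\xi\,\omega=0$. The Poincar\'e inequality and integration along the necks give $\|\xi\|^2_{L^2(A_j)}\leq C|\log\varepsilon|D(\xi)$. By \eqref{neck}, $D(\xi)\leq C\varepsilon^2|\log\varepsilon|$.

On $\Omega'$ we have $\widetilde U=U_0$ and $\Delta^2\xi=0$. Hence $\xi\to0$ there with all derivatives in $p$. The derivatives of $f$ in $x$ are also $O(\varepsilon)$, so the same argument applies to the derivatives of $\xi$ in $x$.
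\end{proof}

\subsection{Small perturbations}\label{small}

Let $\mathcal K$ be a compact family of positive metrics that are Euclidean on $\Omega$, and let $a_1,\dots,a_m\in\Omega$ be distinct. Fix $k\geq3$, the corresponding $h$ and $\mu$ from Lemma \ref{model}, finitely many distinct points $z_j\in\mathbb A$, and $C_0>0$. For small $r>0$ put $y_{ij}=a_i+rz_j$, and choose strengths $0\leq\eta_{ij}\leq C_0r^k$. Given $g\in\mathcal K$, define
\begin{equation}\label{gprime}
g'=\exp\Big(\mu(\eta_{ij})\,h\Big(\frac{y-y_{ij}}{r^2}\Big)\Big)\quad\text{on }B_{ij}:=B_{r^2}(y_{ij}),\qquad g'=g\quad\text{elsewhere}.
\end{equation}
Note that $dv_{g'}=dv_g$. The constants below do not depend on $r$, $g$ or the $\eta_{ij}$.

\begin{proposition}\label{point}
{\rm(a)} We have $\kappa(g')=\kappa(g)-4\pi^2\sum_{i,j}\eta_{ij}$, and
\[
\|g'-g\|_{C^l}\leq C_l\,r^{k/2-2l},\qquad|E_{g'}(\phi)-E_g(\phi)|\leq Cr^{k/2}E_g(\phi).
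\]
{\rm(b)} Let $p,x_1,\dots,x_m$ lie in a fixed compact subset of $\Omega$, at distance at least $r$ from all $y_{ij}$. Then
\[
U^x_{g'}(p)-U^x_g(p)=8\pi^2\sum_{i,j}\eta_{ij}G_g(p,y_{ij})+\mathcal R(p,x),\qquad|\partial_{p,x}^\gamma\mathcal R|\leq C_\gamma r^{k+1-|\gamma|}.
\]
\end{proposition}

\begin{proof}
The first two claims in (a) follow from Lemma \ref{model} by scaling. Let $\mathsf B$ be the bilinear form of $E_{g'}-E_g$. It is an integral over $\bigcup B_{ij}$ that involves only first and second derivatives. Put
\[
[\phi]^2=\sum_{i,j}\int_{B_{ij}}\big(|\nabla^2\phi|^2+r^{-4}|\nabla\phi|^2\big)dy .
\]
By Hardy's inequality and \eqref{coer}, $[\phi]^2\leq CE_g(\phi)$. Rescaling each $B_{ij}$ to the unit ball gives
\begin{equation}\label{B}
|\mathsf B(\phi,\varphi)|\leq Cr^{k/2}[\phi][\varphi],\qquad|(\mathsf B-\mathsf B_1)(\phi,\varphi)|\leq Cr^k[\phi][\varphi],
\end{equation}
where $\mathsf B_1$ is the part of $\mathsf B$ that is linear in the amplitudes $\mu(\eta_{ij})$. This completes (a), and shows that $g'$ is positive for small $r$.

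Write $U=U^x_g$, $G_p=G_g(p,\cdot)$ and $G_{g'}(p,\cdot)=G_p+\xi_p$. Subtract the equations \eqref{profile} for $g'$ and $g$, and integrate against $G_{g'}(p,\cdot)$. We obtain
\begin{equation}\label{rep}
U^x_{g'}(p)-U(p)=-\mathsf B(U,G_p+\xi_p)-2\sum_{i,j}\int_{B_{ij}}Q_{g'}\,(G_p+\xi_p)\,dy .
\end{equation}
By \eqref{green}, on the balls $B_{ij}$ we have
\begin{equation}\label{der}
|\nabla^lU|+|\nabla^lG_p|\leq C_lr^{-l}\quad\text{for }l\geq1,
\end{equation}
and hence $[U]+[G_p]\leq Cr$. The function $\xi_p$ is smooth, $\int\xi_p\,\omega=0$, and $E_{g'}(\xi_p)=-\mathsf B(G_p,\xi_p)$. Thus $\|\xi_p\|_{H^2}\leq Cr^{k/2+1}$.

We now estimate the terms of \eqref{rep}. By \eqref{B}, both $\mathsf B(U,\xi_p)$ and $(\mathsf B-\mathsf B_1)(U,G_p)$ are $O(r^{k+2})$. Integration by parts gives
\[
\mathsf B_1(U,G_p)=\sum_{i,j}\mu(\eta_{ij})\int_{B_{ij}}\Big\langle h\Big(\frac{y-y_{ij}}{r^2}\Big),\mathcal T\Big\rangle\,dy ,
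\]
where $\mathcal T$ is a linear combination, with constant coefficients, of products $\partial^\gamma U\,\partial^{\gamma'}G_p$ with $|\gamma|,|\gamma'|\geq1$ and $|\gamma|+|\gamma'|=4$. By \eqref{der}, $|\nabla^k\mathcal T|\leq Cr^{-4-k}$. By Lemma \ref{model}(a), we may subtract from $\mathcal T$ its Taylor polynomial of degree $k-1$ at $y_{ij}$. Therefore $|\mathsf B_1(U,G_p)|\leq Cr^{8}r^{2k}r^{-4-k}=Cr^{k+4}$.

Next, $|Q_{g'}|\leq Cr^{k-8}$ on $B_{ij}$. By H\"older's inequality,
\[
\int_{B_{ij}}|Q_{g'}\xi_p|\,dy\leq Cr^{k-1/2}\|\xi_p\|_{L^{16}}\leq Cr^{k+1}.
\]
Finally, the oscillation of $G_p$ on $B_{ij}$ is $O(r)$. So Lemma \ref{model}(b) gives
\[
-2\int_{B_{ij}}Q_{g'}G_p\,dy=8\pi^2\eta_{ij}G_p(y_{ij})+O(r^{k+1}).
\]
This proves (b) for $\gamma=0$. The right-hand side of \eqref{rep} is linear in $G_p$ and affine in $U$, and the functions $(r\partial_p)^\gamma G_p$ and $(r\partial_x)^\gamma U$ also satisfy \eqref{der}. The same estimates therefore apply to all derivatives.
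\end{proof}

\section{Proof of the main theorem}\label{s6}

We now assume the hypotheses of Theorem \ref{thmA}. By Lemma \ref{flat}, we may also assume that $g_N$ is Euclidean on a ball and that $g_0$ is Euclidean on a small ball $\Omega$. Fix distinct points $a_1,\dots,a_m\in\Omega$ and take $\omega$ supported outside $\overline\Omega$. Vectors of parameters are measured in the maximum norm.

Let $x(s)=(a_1+se_1,\dots,a_m+se_1)$. For a positive metric $g$ that is Euclidean near these points, put
\[
\psi_g(s)=\big(s\,\Psi_i'(g,x(s)),\ s^2\,\Psi_i''(g,x(s))\big)_{i=1}^m .
\]
If $g$ is Euclidean near the $a_i$, let $c_j(g)\in\R^{5m}$ be the coefficient of $s^j$ in the Taylor series of $\psi_g$ at $0$. Then $c_0=0$, and only $4m$ components of $c_1$ can be nonzero. We identify $c_1$ with these components.

We first arrange to control $\kappa$, $c_1$ and $c_2$.

\begin{proposition}\label{base}
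There is a continuous family of positive metrics $g^{(0)}_\theta$ on $M$, indexed by $\theta\in\Theta_0=[-1,1]^{9m+1}$ and Euclidean on a fixed neighborhood of the $a_i$, such that
\[
|F_0(g^{(0)}_\theta)-\theta|\leq1/4 .
\]
Here $F_0(g)$ is obtained by multiplying the components of $(\kappa(g)-8\pi^2m,\,c_1(g),\,c_2(g))$ by fixed positive constants.
\end{proposition}

\begin{proof}
Put
\[
\alpha=\frac{\kappa(g_N)}{4\pi^2}-2,\qquad\eta_0=\frac{\kappa(g_0)}{4\pi^2}+\ell\alpha-2m .
\]
Both numbers are positive by hypothesis. Take $b$, $z_j$ and $t_j$ from Lemma \ref{cone}(b), and $\eta_*$ from Lemma \ref{model} with $k=1$. Write $\theta=(\vartheta,\theta_1,\dots,\theta_m)$ with $\theta_i\in[-1,1]^9$. Fix an integer $J\geq2\eta_0/\eta_*$, and fix $\tau\in(0,1/3)$ such that $\tau^2\sum_{i,j}t_j(\theta_i)\leq\min\{\eta_0/2,\eta_*\}$ for all $\theta$.

By a sphere of strength $\eta$ we mean the conformal class in Lemma \ref{model}(c), with a representative that is Euclidean near the point at infinity. For small $\delta>0$ we attach the following summands to $M_0$:
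\begin{itemize}
\item a copy of $N$ at each of the $8m$ points $a_i\pm\delta e_l$, and $\ell-8m$ more copies at fixed points of $\Omega$ different from the $a_i$;
\item a sphere of strength $\tau^2t_j(\theta_i)$ at each point $a_i+\tau\delta z_j$;
\item $J$ spheres at further fixed points of $\Omega$, each of strength
\[
\frac1J\Big(\eta_0-\frac{\eta_0\vartheta}{4}-\tau^2\sum_{i,j}t_j(\theta_i)\Big)\in[0,\eta_*].
\]
\end{itemize}
The resulting manifold is diffeomorphic to $M$. By Proposition \ref{sum}, the metrics $g_\varepsilon$ are positive for small $\varepsilon$, and $\kappa(g_\varepsilon)-8\pi^2m=\pi^2\eta_0\vartheta$. As $\varepsilon\to0$, the function $\beta_i(p;x)$ converges in $C^2$ near $(a_i;x(0))$, uniformly in $\theta$. Up to an additive constant, the limit is
\[
\alpha\sum_{l,\pm}\log\Big|\frac{p-a_i}{\delta}\pm e_l\Big|+\tau^2\sum_jt_j(\theta_i)\,f_{z_j}\Big(\frac{p-a_i}{\tau\delta}\Big)+\widetilde\beta_i(p;x),
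\]
where $\widetilde\beta_i$ is bounded in $C^2$ independently of $\delta$ and $\theta$.

The function $\alpha\sum_{l,\pm}\log|p\pm e_l|$ has the same first and second derivatives at $0$ as $2\alpha|p|^2$. Let $c_{1,i}$ and $c_{2,i}$ be the $i$-th blocks of $c_1$ and $c_2$. Lemma \ref{cone}(b) gives
\[
\lim_{\varepsilon\to0}\ \frac1b\Big(\frac\delta\tau\,c_{1,i}(g_\varepsilon),\ \delta^2c_{2,i}(g_\varepsilon)\Big)=\theta_i+O(\delta).
\]
It remains to fix $\delta$ small and then $\varepsilon$ small.
\end{proof}

Let $\Theta=\Theta_0\times\prod_{n\geq1}[-1,1]^{5m}$, with the product topology. We write its points as $\theta=(\theta_n)_{n\geq0}$. This space is a Hilbert cube, so every continuous map $\Theta\to\Theta$ has a fixed point by Schauder's theorem.

\begin{proposition}\label{family}
There are a continuous family $(g_\theta)_{\theta\in\Theta}$ of smooth positive metrics on $M$, and positive numbers $s_k\to0$ and $\delta_k$, $k\geq3$, such that:
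\begin{enumerate}
\item[(a)] for each $k$, all $g_\theta$ are Euclidean on a fixed neighborhood of the points of $x(s_k)$;
\item[(b)] for any continuous maps $\sigma_k:\Theta\to\R^{5m}$ with $|\sigma_k|\leq\delta_k$, there is $\theta\in\Theta$ with
\[
\kappa(g_\theta)=8\pi^2m\qquad\text{and}\qquad\Psi(g_\theta,x(s_k))+\sigma_k(\theta)=0\quad\text{for all }k\geq3 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Starting from Proposition \ref{base}, we construct metrics $g^{(n)}_\theta$ that depend continuously on $\theta_0,\dots,\theta_n$, together with radii $r_n$ and functionals $F_n$. Two steps are assigned to each order $k\geq3$: the \emph{evaluation step} $n=2k-5$ and the \emph{Taylor step} $n=2k-4$.

\smallskip\noindent\emph{The inductive step.} Let $\mathcal K$ be the compact family constructed in step $n-1$. Its members are Euclidean on a fixed neighborhood of the $a_i$ and of the points of $x(r_l)$, $1\leq l<n$. For small $r>0$ define
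\[
F_n(g)=\frac1{R\,r^k}\Big(\psi_g(r)-\sum_{j<k}r^jc_j(g)\Big),\quad\Lambda=T_k'\qquad\text{in an evaluation step},
\]
and
\[
F_n(g)=\frac1R\,c_k(g),\quad\Lambda=T_k\qquad\text{in a Taylor step}.
\]
By Taylor's theorem we can fix $R=R_n$ so that $|F_n|\leq1/8$ on $\mathcal K$ for all small $r$. Take $z_j$ and $t_j$ from Lemma \ref{cone}(a). Let $\theta_{n,i}\in[-1,1]^5$ be the $i$-th block of $\theta_n$. For $g=g^{(n-1)}_\theta$, define $g^{(n)}_\theta=g'$ by \eqref{gprime} with
\[
\eta_{ij}=r^k\,t_j(\theta_{n,i}).
\]

Apply Proposition \ref{point}(b) for $|p-a_i|\leq r$. By \eqref{green}, the change in $\beta_i$ is the sum of
\[
r^k\sum_jt_j(\theta_{n,i})\,f_{z_j}\Big(\frac{p-a_i}{r}\Big),
\]
a constant, and a function whose derivatives of order $l\geq1$ in $(p,x)$ are $O(r^{k+1-l})$. Hence, as functions of $s$,
\begin{equation}\label{change}
r^{-k}\big(\psi_{g'}(rs)-\psi_g(rs)\big)=\Big(\sum_jt_j(\theta_{n,i})\,Tf_{z_j}(s)\Big)_{i=1}^m+O(r)\quad\text{in }C^k([-1,1]).
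\end{equation}
In both kinds of step this gives $F_n(g')=F_n(g)+\theta_n+O(r)$.

The earlier functionals $F_l$, $l<n$, involve only $\kappa$, the coefficients $c_j$ with $j<k$, and the values of $\psi$ at earlier radii. By \eqref{change}, these $c_j$ change by $O(r^{k-j})$. By Proposition \ref{point}, the other quantities change by $O(r^{k-1})$. We may therefore fix $r=r_n$ so small that, for all $\theta$,
\begin{enumerate}
\item[(i)] $|F_n(g')-\theta_n|\leq1/4$;
\item[(ii)] $|F_l(g')-F_l(g)|\leq2^{-n-2}$ for $0\leq l<n$;
\item[(iii)] $E_{g'}\geq(1-2^{-n})E_g$, and $\|g'-g\|_{C^l}\leq2^{-n}$ for all integers $0\leq l<k/4$;
\item[(iv)] $g$ is Euclidean on the disjoint balls $B_{4r_n}(a_i)$, and $r_n\leq r_{n-1}/8$, where $r_0=1$.
\end{enumerate}
Step $n$ changes the metric only where $3r_n/2<|y-a_i|<4r_n$ for some $i$. By (iv), the annuli $r_n/2<|y-a_i|<3r_n/2$ remain Euclidean at all later steps. This completes the induction.

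\smallskip\noindent\emph{The limit.} Since $k\to\infty$ with $n$, (iii) shows that $g^{(n)}_\theta$ converges in $C^\infty$, uniformly in $\theta$. The perturbations have disjoint supports and tend to zero, so the limit $g_\theta$ is a smooth metric. It is positive because $\prod_n(1-2^{-n})>0$. Put $s_k=r_{2k-5}$. Then (a) holds.

By (ii), for each $n$ the functions $F_n(g^{(l)}_\theta)$ converge uniformly as $l\to\infty$. By (i), (ii) and Proposition \ref{base}, the limit $\Phi_n$ is continuous and satisfies
\[
|\Phi_n(\theta)-\theta_n|\leq1/2 .
\]

\smallskip\noindent\emph{The fixed point.} Put $\delta_k=R_{2k-5}\,s_k^{k-1}/2$, and let $\sigma_k$ be as in (b). Define
\[
\varrho_n(\theta)=\frac1{R_ns_k^k}\big(s_k\sigma_{k,i}'(\theta),\ s_k^2\sigma_{k,i}''(\theta)\big)_{i=1}^m\quad\text{if }n=2k-5,
\]
and $\varrho_n=0$ if $n$ is even. Then $|\varrho_n|\leq1/2$. Hence
\[
\theta\longmapsto\big(\theta_n-\Phi_n(\theta)-\varrho_n(\theta)\big)_{n\geq0}
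\]
is a continuous map from $\Theta$ to itself. At a fixed point $\theta$ we have $\Phi_n(\theta)+\varrho_n(\theta)=0$ for all $n$.

The equations with $n$ even say that $\kappa(g_\theta)=8\pi^2m$ and that $c_j(g^{(l)}_\theta)\to0$ as $l\to\infty$, for every $j$. Moreover $\psi_{g^{(l)}_\theta}(s_k)\to\psi_{g_\theta}(s_k)$, by the continuity of $\Psi$. The equation with $n=2k-5$ thus becomes $\Psi(g_\theta,x(s_k))+\sigma_k(\theta)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\mathcal K=\{g_\theta:\theta\in\Theta\}$ be the compact family from Proposition \ref{family}. For each $k\geq3$, apply Theorem \ref{reduction} to $\mathcal K$ and $x=x(s_k)$. Choose $\lambda\leq1/k$ so small that $\sup_{\mathcal K}|\sigma_\lambda|\leq\delta_k$ and that the errors in the masses are at most $1/k$. Put $\sigma_k(\theta)=\sigma_\lambda(g_\theta)$.

Proposition \ref{family}(b) gives a single smooth positive metric $g=g_\theta$ that satisfies the conditions of Theorem \ref{reduction} for every $k$. We obtain smooth solutions $u_k$ of \eqref{main}. Since $s_k\to0$, the measures $e^{4u_k}dv_g$ converge weakly to $\frac{8\pi^2}3\sum_i\delta_{a_i}$, and so $\max_Mu_k\to\infty$.

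By \eqref{GB}, $\chi(N)>2$. Hence $H_2(N;\mathbb Z_2)\neq0$, and $M$ is not a sphere. By the Ferrand--Obata theorem \cite{Fe}, a closed manifold that is not conformal to the round sphere has a compact conformal group. An isometry between two of the metrics $e^{2u_k}g$ belongs to this group. Since $\max_Mu_k\to\infty$, each isometry class contains only finitely many of these metrics.
\end{proof}

Corollary \ref{corB} follows by taking $M_0=\Sp$, $N$ as in Lemma \ref{example}, and $\ell=8m$.

\begin{thebibliography}{99}

\bibitem{Ad} D. R. Adams, \emph{A sharp inequality of J. Moser for higher order derivatives}, Ann. of Math. 128 (1988), 385--398.

\bibitem{AN} M. Ahmedou and C. B. Ndiaye, \emph{Morse theory and the resonant $Q$-curvature problem}, arXiv preprint, 2014.

\bibitem{BDOP} S. Baraket, M. Dammak, T. Ouni and F. Pacard, \emph{Singular limits for a 4-dimensional semilinear elliptic problem with exponential nonlinearity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007), 875--895.

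\bibitem{Br} S. Brendle, \emph{Blow-up phenomena for the Yamabe equation}, J. Amer. Math. Soc. 21 (2008), 951--979.

\bibitem{BM} S. Brendle and F. C. Marques, \emph{Blow-up phenomena for the Yamabe equation II}, J. Differential Geom. 81 (2009), 225--250.

\bibitem{CS} R. Caju and A. Silva Santos, \emph{Multiple blow-up phenomena for $Q$-curvature in high dimensions}, arXiv preprint, December 2025.

\bibitem{CY} S.-Y. A. Chang and P. C. Yang, \emph{Extremal metrics of zeta function determinants on 4-manifolds}, Ann. of Math. 142 (1995), 171--212.

\bibitem{CL} C.-C. Chen and C.-S. Lin, \emph{Sharp estimates for solutions of multi-bubbles in compact Riemann surfaces}, Comm. Pure Appl. Math. 55 (2002), 728--771.

\bibitem{CMM} M. Clapp, C. Mu\~noz and M. Musso, \emph{Singular limits for the bi-Laplacian operator with exponential nonlinearity in $\R^4$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008), 1015--1041.

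\bibitem{DM} Z. Djadli and A. Malchiodi, \emph{Existence of conformal metrics with constant $Q$-curvature}, Ann. of Math. 168 (2008), 813--858.

\bibitem{DR} O. Druet and F. Robert, \emph{Bubbling phenomena for fourth-order four-dimensional PDEs with exponential growth}, Proc. Amer. Math. Soc. 134 (2006), 897--908.

\bibitem{Fe} J. Ferrand, \emph{The action of conformal transformations on a Riemannian manifold}, Math. Ann. 304 (1996), 277--291.

\bibitem{Fo} L. Fontana, \emph{Sharp borderline Sobolev inequalities on compact Riemannian manifolds}, Comment. Math. Helv. 68 (1993), 415--454.

\bibitem{GKW1} L. Gong, S. Kim and J. Wei, \emph{Compactness and non-compactness theorems of the fourth-order and sixth-order constant $Q$-curvature problems}, arXiv:2502.14237.

\bibitem{GKW2} L. Gong, S. Kim and J. Wei, \emph{Noncompactness for the constant $Q_{2N}$-curvature problem}, arXiv:2610.07992.

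\bibitem{GKW3} L. Gong, S. Kim and J. Wei, \emph{An ambient metric framework for sharp compactness of the constant $Q_{2N}$-curvature problem}, arXiv:2611.06551.

\bibitem{GL} L. Gong and Y. Y. Li, \emph{Conformal metrics of constant scalar curvature with unbounded volumes}, Proc. Lond. Math. Soc. (2025).

\bibitem{Gu} M. J. Gursky, \emph{The principal eigenvalue of a conformally invariant differential operator, with an application to semilinear elliptic PDE}, Comm. Math. Phys. 207 (1999), 131--143.

\bibitem{Je} F. Jenni, \emph{\"Uber den ersten Eigenwert des Laplace-Operators auf ausgew\"ahlten Beispielen kompakter Riemannscher Fl\"achen}, Comment. Math. Helv. 59 (1984), 193--203.

\bibitem{KMS} M. A. Khuri, F. C. Marques and R. M. Schoen, \emph{A compactness theorem for the Yamabe problem}, J. Differential Geom. 81 (2009), 143--196.

\bibitem{LLL} J. Li, Y. Li and P. Liu, \emph{The $Q$-curvature on a 4-dimensional Riemannian manifold $(M,g)$ with $\int_MQ\,dV_g=8\pi^2$}, Adv. Math. 231 (2012), 2194--2223.

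\bibitem{Ma} A. Malchiodi, \emph{Compactness of solutions to some geometric fourth-order equations}, J. Reine Angew. Math. 594 (2006), 137--174.

\bibitem{Mq} F. C. Marques, \emph{Compactness and non-compactness for Yamabe-type problems}, in: Contributions to Nonlinear Elliptic Equations and Systems, Birkh\"auser, 2015, 121--131.

\bibitem{Nd} C. B. Ndiaye, \emph{Algebraic topological methods for the supercritical $Q$-curvature problem}, Adv. Math. 277 (2015), 56--99.

\bibitem{SU} A. Strohmaier and V. Uski, \emph{An algorithm for the computation of eigenvalues, spectral zeta functions and zeta-determinants on hyperbolic surfaces}, Comm. Math. Phys. 317 (2013), 827--869.

\bibitem{WZ} J. Wei and C. Zhao, \emph{Non-compactness of the prescribed $Q$-curvature problem in large dimensions}, Calc. Var. Partial Differential Equations 46 (2013), 123--164.

\end{thebibliography}

\end{document}
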